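\documentclass[10pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{question}{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sJ}{\mathsf{J}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tRes}{tRes}
\DeclareMathOperator{\tInd}{tInd}
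\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\Jan}{Jan}
\DeclareMathOperator{\KZ}{KZ}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\spn}{span}

\begin{document}
\title{Lusztig's $a$-function, Jack functions, and truncated induction for complex reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every complex reflection group and every rational parameter we construct a Laplace--Beltrami operator on class functions whose eigenvalues are given by the valuations and degrees of the Schur elements of the Hecke algebra. Its eigenfunctions generalise the Jack polynomials. This extends to groups with no symplectic resolution the structure suggested by Gordon's description of the $a$-function as a Morse function on quiver varieties.

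The leading part of the operator has Lusztig's $a$-function as its spectrum, and we prove that it commutes with restriction to parabolic subgroups. It follows that a unitriangular change of basis turns truncated induction into ordinary induction. We deduce a Bala--Carter theorem for all complex reflection groups, which distributes the values of the $a$-function among the elliptic conjugacy classes of parabolic subgroups. The proofs use category $\cO$ for rational Cherednik algebras and the growth of KZ monodromy as a function of the parameter.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Gordon showed in \cite{Gor} that two invariants of the irreducible characters of $W=\mu_\ell\wr\mathfrak S_n$, the $c$-function and the $a$-function, are the critical values of Morse functions on quiver varieties. These varieties are symplectic resolutions of $(\h\oplus\h^*)/W$. Outside this family, which includes the symmetric groups, the only irreducible complex reflection group with such a resolution is $G_4$, \cite{Bel}.

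We show that the linear algebra one would expect to extract from a resolution is present for every complex reflection group. The $a$-function is the spectrum of an explicit operator on class functions, and this operator commutes with parabolic restriction. As a result the $a$-function behaves like a \emph{perfect} Morse function: nothing is lost when parabolic induction is replaced by its leading term.

\subsection{The functions}\label{functions}
Let $W\subset GL(\h)$ be a finite complex reflection group and let $k$ be a rational parameter for $W$, see \ref{param}. Three numbers are attached to each $E\in\Irr W$.
\begin{enumerate}
\item The scalar $c_E$ by which a central linear combination of the reflections acts on $E$. It orders category $\cO$ for the rational Cherednik algebra.
\item Lusztig's invariant $a_E=-\val s_E$, where $s_E\in\C[q^{\pm1}]$ is the Schur element of $E$ for the Hecke algebra.
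\item Its companion $\bar a_E=\deg s_E$.
\end{enumerate}
They are related by $c_E=a_E-\bar a_E$.

\subsection{Quiver varieties}\label{motivation}
In \cite[Sections 5 and 9]{Gor} a two-dimensional torus acts on the resolution, scaling $\h$ and $\h^*$ separately. The $a$-function comes from one factor and the $c$-function from the hyperbolic subgroup. The subgroups in between give a pencil of Morse functions which all have the same attracting sets. The critical values of such a function are also the eigenvalues of multiplication by a divisor in equivariant cohomology. This operator is triangular in the stable basis, \cite{MO}, and self-adjoint for the intersection form. Our first theorem produces an operator with these properties for all $W$.

\subsection{Jack functions}\label{thm1}
Let $\cC(W)$ be the space of complex class functions on $W$, and set $d(w)=\dim\h^w$. For $\alpha>0$ put
$$\langle f,g\rangle_\alpha=\frac1{|W|}\sum_{w\in W}\alpha^{d(w)}f(w)\overline{g(w)},\qquad \langle f,g\rangle=\langle f,g\rangle_1 .$$
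The \emph{Jack function} $P_E(\alpha)$ is the unique element of $\chi_E+\spn\{\chi_F:c_F<c_E\}$ which is orthogonal to this span for $\langle\, ,\rangle_\alpha$. Define operators on $\cC(W)$ by
\begin{equation}\label{defJ}
\sJ\chi_E=\sum_{F:\,c_F<c_E}(c_E-c_F)\langle d\chi_E,\chi_F\rangle\,\chi_F,\qquad
\sD_\alpha\chi_E=(\alpha a_E-\bar a_E)\chi_E+(1-\alpha)\sJ\chi_E .
\end{equation}
Let $\prec$ be the partial order generated by setting $F\prec E$ when $\chi_F$ occurs in $\sJ\chi_E$.

\begin{thm}
Let $W$ be a complex reflection group, let $k$ be a rational parameter and let $\alpha>0$.
\begin{enumerate}
\item[(i)] The operator $\sD_\alpha$ is self-adjoint for $\langle\, ,\rangle_\alpha$.
\item[(ii)] If $F\prec E$ then $a_F\leq a_E$ and $\bar a_F\geq\bar a_E$.
\item[(iii)] We have $\sD_\alpha P_E(\alpha)=(\alpha a_E-\bar a_E)P_E(\alpha)$, and $P_E(\alpha)\in\chi_E+\spn\{\chi_F:F\prec E\}$.
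\end{enumerate}
\end{thm}

One consequence is a generalisation of the Shephard--Todd factorisation of $\sum_w\alpha^{d(w)}$, see \ref{minors}.

\subsection{Restriction}\label{thm2}
The coefficient of $\alpha$ in $\sD_\alpha$ is the operator
$$\sA=\sA_W:\ \chi_E\longmapsto a_E\chi_E-\sJ\chi_E ,$$
whose eigenvalues are the $a_E$. A parabolic subgroup $W'$ inherits a parameter from $k$, so it has an operator $\sA_{W'}$. Our other results rest on the following theorem.

\begin{thm}
For every parabolic subgroup $W'$ of $W$ we have $\Res^W_{W'}\circ\sA_W=\sA_{W'}\circ\Res^W_{W'}$.
\end{thm}

\subsection{Truncated induction}\label{thm3}
Write $[E:E']$ for the multiplicity of $E'\in\Irr W'$ in $E$. Lusztig's truncated induction is the linear map
$$\tInd_{W'}^W:\ \chi_{E'}\longmapsto\sum_{E:\,a_E=a_{E'}}[E:E']\,\chi_E .$$
For Coxeter groups it is the operation from which families and constructible characters are built, \cite{L84,L03}. Let $\Dist(W)$ be the orthogonal complement in $\cC(W)$ of all truncated inductions from proper parabolic subgroups. We grade $\cC(W)$ by placing $\chi_E$ in degree $a_E$; then $\Dist(W)$ is a graded subspace. An element $w\in W$ is \emph{elliptic} if $\h^w=\h^W$.

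\begin{thm}
Let $W$ be a complex reflection group and let $k$ be a rational parameter.
\begin{enumerate}
\item[(i)] If $[E:E']\neq0$ then $a_E\geq a_{E'}$.
\item[(ii)] There are canonical automorphisms $h_W$ of the spaces $\cC(W)$, with $h_W\chi_E\in\chi_E+\spn\{\chi_F:a_F>a_E\}$, such that for every parabolic subgroup $W'$
$$\Ind_{W'}^W\circ\, h_{W'}=h_W\circ\tInd_{W'}^W .$$
\item[(iii)] The dimension of $\Dist(W)$ is the number of elliptic conjugacy classes of $W$. Truncated induction gives an isomorphism of graded spaces
$$\bigoplus_{W'}\Dist(W')^{N_W(W')}\xrightarrow{\ \sim\ }\cC(W),$$
where $W'$ runs over the parabolic subgroups up to conjugacy.
\end{enumerate}
\end{thm}

Part (iii) has the shape of the Bala--Carter classification of nilpotent orbits by distinguished orbits of Levi subalgebras, \cite{BC}. For Coxeter groups Part (i) is due to Lusztig and follows from positivity of Schur elements, which is not available in the complex case. For Coxeter groups we also obtain a uniform proof of the recursive description of the $a$-function, which was known from a case-by-case analysis, see \ref{coxeter}.

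\subsection{The case $W=\mathfrak S_n$}
Take $\h=\C^n$ and the usual weight function, so that $a_\lambda=n(\lambda)$ and $\bar a_\lambda=n({}^t\lambda)$. After tensoring with the sign character, $P_\lambda(\alpha)$ becomes the Jack polynomial labelled by ${}^t\lambda$, and $\sD_\alpha$ becomes the Laplace--Beltrami operator of \cite{Sta}. Diaconis and Hanlon interpreted this operator in terms of the measure $\alpha^{d(w)}$, \cite{DH}. It appears on the Hilbert scheme in the work of Nakajima and Lehn, \cite{Nak,Leh}. The map $h_W$ sends $\chi_\lambda$ to the character induced from the sign character of $\mathfrak S_{{}^t\lambda}$, so its matrix consists of Kostka numbers. The closest relatives for wreath products are Uglov's functions, \cite{Ugl}. For those groups the compatibility of the $a$-function with the relevant orders is studied in \cite{Gor,CGG}.

\subsection{Method}
We vary the parameter along the complex line $zk$, so that $q=e^{2\pi iz}$. The operator $\sJ$ turns out to be the sum of the Jantzen sums of category $\cO$ over one period in $z$. For $\re z>0$ the KZ images of the standard modules are periodic lattices, and for $\re z<0$ they are different periodic lattices. The Jantzen sums measure the difference. On the other hand, monodromy matrices are entire functions of $z$ of exponential type. By a theorem of Lindel\"of, a periodic pattern of zeros of such functions must have the same density to the left as to the right. This balance is Theorem \ref{thm2}.

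Our arguments treat all groups alike, although the facts about Hecke algebras quoted in \ref{hecke} depend on the classification. The geometry of \ref{motivation} serves only as a guide. We do not construct a space on which $\sD_\alpha$ is a cup product, and we prove nothing about infinite Coxeter groups.

\subsection{Organisation}
Section 2 collects what we need about Hecke and Cherednik algebras. We calculate Jantzen sums in Section 3 and compare them with Schur elements in Section 4. Theorems \ref{thm2}, \ref{thm1} and \ref{thm3} are proved in Sections 5, 6 and 7 respectively. Section 8 contains two questions.

\subsection{Notation}
A parabolic subgroup is the stabiliser of a point of $\h$. A star denotes the adjoint for $\langle\,,\rangle$. Since $d(w)=d(w^{-1})$, the matrix $\langle d\chi_E,\chi_F\rangle$ is real and symmetric.

\section{Hecke algebras and rational Cherednik algebras}

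\subsection{Parameters and the $c$-function}\label{param}
For a reflecting hyperplane $H$ choose $\alpha_H\in\h^*$ with kernel $H$. Let $W_H$ be its pointwise stabiliser, of order $e_H$, and let $s_H\in W_H$ have determinant $e^{2\pi i/e_H}$. If $s$ is a reflection in $H$ we write $\alpha_s=\alpha_H$. A \emph{parameter} is a $W$-invariant family of rational numbers $k=(k_{H,\xi})$, where $\xi\in\Irr W_H$, normalised by $\sum_\xi k_{H,\xi}=0$. Let $\varepsilon_\xi\in\C W_H$ be the idempotent of $\xi$ and put
$$\bc_H=-e_H\sum_\xi k_{H,\xi}\,\varepsilon_\xi,\qquad \bc=\sum_H\bc_H=\sum_s c(s)s ,$$
where $s$ runs over the reflections. The element $\bc$ is central and acts on $E$ by a rational number $c_E$. The operator
$$(\sC f)(w)=\sum_s c(s)f(ws)$$
on $\cC(W)$ satisfies $\sC\chi_E=c_E\chi_E$. Writing $d$ also for multiplication by $d$, we see from \eqref{defJ} that
\begin{equation}\label{skew}
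\sJ-\sJ^*=d\,\sC-\sC\,d .
\end{equation}
Replacing $k$ by $-k$ replaces $\sJ$ by $\sJ^*$.

\subsection{Hecke algebras and the $a$-function}\label{hecke}
Suppose that $k$ is integral. The Hecke algebra $\cH$ is the quotient of the group algebra over $\C[q^{\pm1}]$ of the braid group of $W$ by the relations
$$\prod_\xi\big(T_H-\xi(s_H)q^{k_{H,\xi}}\big)=0,$$
where $T_H$ is a braid reflection lifting $s_H$, \cite{BMR}. It is free of rank $|W|$, \cite{Eti}. It has the canonical symmetrising trace $\tau$ of \cite{BMM}, whose existence is now known for all $W$, \cite{CCPP}.

By \cite{Mal}, after replacing $k$ by a positive multiple, $\C(q)\cH$ is split semisimple. Its simple modules $M_E$ correspond to $E\in\Irr W$ by specialisation at $q=1$, and $\tau=\sum_E s_E^{-1}\Tr_{M_E}$ with $s_E\in\C[q^{\pm1}]$. We define $a_E$ and $\bar a_E$ as in \ref{functions}. The formula for the sum of the valuation and the degree of a Schur element, \cite{BMM} and \cite[Section 4.3]{Chl}, reads
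\begin{equation}\label{aminusa}
a_E-\bar a_E=c_E .
\end{equation}
For a Coxeter group with weight function $L$ one takes $k_{H,1}=L(s_H)/2$. Then $a_E$ is the invariant of \cite{L03}.

Multiplying $k$ by a positive integer multiplies $a_E$, $\bar a_E$, $c_E$ and $\sJ$ by that integer. This defines $a_E$ and $\bar a_E$ for rational $k$, and shows that our theorems are insensitive to rescaling. So from now on we assume, for $\pm k$ and for $W$ and all its parabolic subgroups, that $k$ is integral, that $\C(q)\cH$ is split, and that every $c_E$ lies in $|W|\Z$.

\subsection{Category $\cO$}\label{catO}
The rational Cherednik algebra with parameter $zk$ is generated by $\C[\h]\rtimes W$ and $\C[\h^*]\rtimes W$ subject to
$$[y,x]=x(y)+z\sum_s c(s)\,\alpha_s(y)\,\frac{s(x)-x}{\alpha_s}\,s\qquad(x\in\h^*,\ y\in\h).$$
Fix $z_0\in\C$. Let $R=\C[[z-z_0]]$ and let $K$ be its field of fractions. We put $q=e^{2\pi iz}$ and $q_0=e^{2\pi iz_0}$. Then $R=\C[[q-q_0]]$, so the algebra $\cH_R=R\cH$ depends only on $q_0$.

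By \cite{GGOR} and \cite[Section 5]{Rou}, category $\cO_R$ is a highest weight category over $R$. Its standard and costandard objects are written $\Delta(E)$ and $\nabla(E)$, and $F$ is lower than $E$ when $z_0(c_E-c_F)\in\Z_{>0}$. The Euler element acts on the degree $m$ part of $\Delta(E)=R[\h]\otimes E$ by $m-zc_E$. The category $\cO_K$ is semisimple, and the canonical map
$$\psi:\Delta(E)\longrightarrow\nabla(E)$$
is injective with cokernel of finite length. We identify the Grothendieck group of objects of finite length with $\Z\Irr W\subset\cC(W)$, by sending the reduction of $\Delta(E)$ modulo $z-z_0$ to $\chi_E$.

\subsection{The KZ-functor and restriction}\label{facts}
Let $\rho_E(z)$ be the monodromy representation of the braid group on $E$ given by the $W$-equivariant flat connection
\begin{equation}\label{KZconn}
\mathrm{d}-z\sum_H\bc_H\frac{\mathrm{d}\alpha_H}{\alpha_H}.
\end{equation}
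It factors through $\cH$ at $q=e^{2\pi iz}$, and $\rho_E(0)=E$. We use the following two facts.
\begin{enumerate}
\item[(a)] There is a projective object $\cP$ of $\cO_R$ with $\End(\cP)^{\rm op}=\cH_R$, such that $\KZ=\Hom(\cP,-)$ sends $\Delta(E)$ to $R\otimes E$ with the action $\rho_E$. See \cite[Section 5]{GGOR} and \cite[Section 5.2]{Rou}.
\item[(b)] For a parabolic subgroup $W'$ there is an exact $R$-linear functor $\Res:\cO_R(W)\to\cO_R(W')$. It induces restriction of characters on Grothendieck groups. It preserves objects with a standard filtration and objects with a costandard filtration. The functor $\KZ$ intertwines it with restriction to the Hecke algebra of $W'$. See \cite[Section 3]{BE} and \cite[Sections 1 and 2]{Sha}, and \cite[Section 6.1]{RSVV} for coefficients in $R$.
\end{enumerate}
The assertion about costandard filtrations holds because induction is biadjoint to $\Res$ and preserves standard filtrations. For flat objects either kind of filtration can be detected modulo $z-z_0$. Our normalisation of $k$ changes the KZ-functor of \cite{GGOR} by a character of the braid group, compatibly with restriction.

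\subsection{Lattices}\label{latt}
Let $X$ be an object of $\cO_K$ or a finite-dimensional $K$-vector space. For $R$-lattices $Y,Y'$ in $X$ put
$$[Y':Y]=[Y'/Z]-[Y/Z],$$
where $Z$ is a lattice contained in both. This is a virtual character in the first case and an integer in the second. By (a), $[\KZ Y':\KZ Y]$ is the value of $[Y':Y]$ at $1\in W$.

Suppose that $X=\bigoplus_{\gamma\in\Q}X_\gamma$, with projections ${\rm pr}_\gamma$. We obtain two new lattices in $X$:
$$\gr^+Y=\bigoplus_\gamma{\rm pr}_\gamma(Y\cap X_{\geq\gamma}),\qquad \gr^-Y=\bigoplus_\gamma{\rm pr}_\gamma(Y\cap X_{\leq\gamma}).$$
The index is additive along filtrations, so $[Y:\gr^\pm Y]=0$. If $X$ has a non-degenerate symmetric form for which the $X_\gamma$ are orthogonal, then the lattice dual to $\gr^+Y$ is $\gr^-(Y^\vee)$, where $Y^\vee$ is dual to $Y$. In our applications $X_\gamma$ is the sum of the isotypic components with $c$-value $\gamma$, either for $W$ or for a specified parabolic subgroup. Being exact, $\KZ$ commutes with $\gr^\pm$.

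\section{Jantzen sums}

\subsection{}\label{jantzen}
Let $\Jan_{z_0}(E)=[\nabla(E):\Delta(E)]$ be the class of the cokernel of $\psi$. This is the sum of the proper terms of the Jantzen filtration. For cyclotomic $q$-Schur algebras such sums were computed in \cite{JM}. We find them in general by differentiating at $z=0$. Let $p_j(w)$ be the trace of $w^j$ on $\h^*$.

\begin{prop}
The coefficient of $\chi_F$ in $\Jan_{z_0}(E)$ is $\langle p_j\chi_E,\chi_F\rangle$ if $j=z_0(c_E-c_F)$ is a positive integer, and is zero otherwise.
\end{prop}

\begin{proof}
Call the coefficient $n_F(z_0)$. The vanishing follows from the eigenvalues of the Euler element, since $\psi$ is bijective in degree zero.

Realise both $\Delta(E)$ and $\nabla(E)$ on the graded $W$-module $\C[\h]\otimes E$, with scalars extended. An element $y\in\h$ acts on $\nabla(E)$ by the derivative $\partial_y$. It acts on $\Delta(E)$ by the Dunkl operator $\partial_y+zY_y$, \cite{DO}, where
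$$Y_y=\sum_s c(s)\,\alpha_s(y)\,\alpha_s^{-1}(s-1)\otimes s .$$
So $\psi(z)$ is the unique graded map which is the identity in degree zero and satisfies $\partial_y\psi=\psi(\partial_y+zY_y)$. In each degree it is polynomial in $z$, and $\psi(0)=1$. Its derivative $\dot\psi$ at $z=0$ vanishes in degree zero and is determined by $[\partial_y,\dot\psi]=Y_y$.

Let $s(\alpha_s)=\lambda_s\alpha_s$. For $u\in\C$ let $s_u$ be the endomorphism of the algebra $\C[\h]$ which multiplies $\alpha_s$ by $u$ and fixes $(\h^*)^s$. The operator
$$\beta_s=\int_1^{\lambda_s}\frac{1-s_u}{1-u}\,\mathrm{d}u$$
multiplies $\alpha_s^mf$, for $f$ a polynomial in $(\h^*)^s$, by $\sum_{j=1}^m(\lambda_s^j-1)/j$. Hence $[\partial_y,\beta_s]=\alpha_s(y)\alpha_s^{-1}(s-1)$, and so $\dot\psi=\sum_sc(s)\,\beta_s\otimes s$.

Fix $w\in W$ and put $\delta(u)=\det_{\h^*}(1-tws_u)$. The graded trace of $ws_u$ on $\C[\h]$ is $1/\delta(u)$. Since $\delta$ has degree at most one in $u$, the graded trace of $w\beta_s$ is
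$$\int_1^{\lambda_s}\frac{-\delta'(u)}{\delta(1)\delta(u)}\,\mathrm{d}u=\frac1{\det(1-tw)}\sum_{j\geq1}\frac{t^j}{j}\big(p_j(ws)-p_j(w)\big).$$
The graded trace of $w\dot\psi$, multiplied by $\det(1-tw)$, is therefore
\begin{equation}\label{first}
\sum_{j\geq1}\frac{t^j}j\big(\sC(p_j\chi_E)-p_j\,\sC\chi_E\big)(w)=\sum_{j\geq1}\frac{t^j}j\sum_F(c_F-c_E)\langle p_j\chi_E,\chi_F\rangle\chi_F(w).
\end{equation}

We calculate the same quantity from the zeros of $\psi$. On the multiplicity space of an irreducible $W$-module in a given degree, the determinant of $\psi$ is $\prod_{z_0}(1-z/z_0)^{l(z_0)}$. Here $l(z_0)$ is the length of the corresponding multiplicity space in the cokernel at $z_0$. So the trace of $\dot\psi$ on this space is $-\sum l(z_0)/z_0$. In the graded character of the cokernel, $\Delta(F)$ starts in degree $z_0(c_E-c_F)$. Thus \eqref{first} equals
$$-\sum_{z_0\neq0}\sum_F\frac{n_F(z_0)}{z_0}\,t^{z_0(c_E-c_F)}\chi_F(w).$$
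Comparing coefficients of $t^j\chi_F$ proves the proposition.
\end{proof}

\subsection{}
If $|W|$ divides $N$ then $p_1+\dots+p_N=Nd$. Proposition \ref{jantzen} therefore gives
\begin{equation}\label{period}
\sum_{0<\re z_0\leq1}\Jan_{z_0}(E)=\sJ\chi_E,\qquad \sum_{-1\leq\re z_0<0}\Jan_{z_0}(E)=\sJ^*\chi_E .
\end{equation}
The map $z_0\mapsto q_0$ sends each of these two strips bijectively onto $\C^*$.

\section{The $a$-function and lattices}

\subsection{Functions of exponential type}\label{exptype}
An entire function $f$ has exponential type if $|f(z)|\leq Ce^{C|z|}$ for some $C$. Let $\cN$ be the field of fractions of the ring of such functions. It contains $\C(q)$, and it embeds in $K$ for each $z_0$. By Gronwall's inequality it contains the matrix entries of $\rho_E(z)$. Lindel\"of's theorem, \cite[Section 2.10]{Boa}, implies that for non-zero $f\in\cN$
\begin{equation}\label{lind}
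\sum_{0<|z_0|\leq r}\frac{\ord_{z_0}f}{z_0}\quad\text{is bounded as }r\to\infty .
\end{equation}

Intertwiners from $M_E$ to $\rho_E$ are the solutions of linear equations with coefficients in $\cN$. The two modules are isomorphic and simple over $\C((z))$, so there is an isomorphism
$$X_E:\cN\otimes_{\C(q)}M_E\longrightarrow(\cN\otimes E,\rho_E).$$
In particular $K\otimes\KZ\Delta(E)\cong KM_E$ at every $z_0$.

\subsection{}\label{twolattices}
The idea that the KZ images of standard modules are determined by the order is familiar from \cite[Section 4]{Rou}. We need the following precise form of it.

\begin{lem}
For each $q_0\in\C^*$ and each $E$ there are $\cH_R$-lattices $\Lambda_E^+\subseteq\Lambda_E^-$ in $KM_E$ with the following property. For every $z_0$ lying over $q_0$, the map $\KZ\psi$ is isomorphic to the inclusion
$$\Lambda_E^+\subseteq\Lambda_E^-\quad\text{if }\re z_0\geq0,\qquad\qquad s_E\Lambda_E^-\subseteq\Lambda_E^+\quad\text{if }\re z_0<0 .$$
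Moreover $\gr^+\cH_R=\bigoplus_E\Hom_R(\Lambda_E^-,\Lambda_E^+)$ inside $K\cH=\bigoplus_E\End_K(KM_E)$.
\end{lem}

\begin{proof}
Take the sign $+$ if $\re z_0\geq0$ and the sign $-$ otherwise. The highest weight order is refined by $\pm c$, so a standard filtration of $\cP$ can be arranged to give
$$\gr^\pm\cP=\bigoplus_E\Delta(E)\otimes_RV_E$$
with $V_E$ free. By the Ext-orthogonality of standard and costandard objects, $\KZ\nabla(E)=\Hom(\cP,\nabla(E))$ is dual to $V_E$. Here $\phi\in\KZ\nabla(E)$ restricts on $\Delta(E)\otimes v$ to $\phi(v)\psi$.

Applying $\KZ$ gives $\gr^\pm\cH_R=\bigoplus_E\KZ\Delta(E)\otimes V_E$. The element $m\otimes v$ acts on $\KZ\nabla(E)$ by $\phi\mapsto\phi(v)\,\psi\circ m$. So, if we use $\psi$ to regard $\KZ\Delta(E)\subseteq\KZ\nabla(E)$ as lattices in $KM_E$, then
\begin{equation}\label{layer}
\gr^\pm\cH_R=\bigoplus_E\Hom_R(\KZ\nabla(E),\KZ\Delta(E)).
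\end{equation}
A pair of lattices $L,L'$ is determined by $\Hom_R(L',L)$ up to a common scalar. The left-hand side of \eqref{layer} depends only on $q_0$ and the sign. The sign $+$ therefore defines $\Lambda_E^\pm$ and proves the claims for $\re z_0\geq0$.

The lattice $\cH_R$ is self-dual for the form $\tau(xy)$. By \ref{latt}, $\gr^-\cH_R$ is dual to $\gr^+\cH_R$. On $\End_K(KM_E)$ the form is $s_E^{-1}\Tr(xy)$, so
$$\gr^-\cH_R=\bigoplus_E\Hom_R(\Lambda_E^+,s_E\Lambda_E^-).$$
Comparison with \eqref{layer} settles the case $\re z_0<0$.
\end{proof}

\subsection{}\label{aformula}
We can now recover the $a$-function from the Jantzen sums.

\begin{prop}
We have
$$a_E\dim E=(\sJ\chi_E)(1)=\sum_{q_0\in\C^*}[\Lambda_E^-:\Lambda_E^+],\qquad \bar a_E\dim E=(\sJ^*\chi_E)(1).$$
In particular $\bar a$ is the $a$-function for the parameter $-k$.
\end{prop}

\begin{proof}
By \eqref{period} and Lemma \ref{twolattices},
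$$(\sJ\chi_E)(1)=\sum_{q_0}[\Lambda_E^-:\Lambda_E^+],\qquad(\sJ^*\chi_E)(1)=\sum_{q_0}[\Lambda_E^+:s_E\Lambda_E^-].$$
The sum of these two numbers is $\dim E\sum_{q_0}\ord_{q_0}s_E=(a_E+\bar a_E)\dim E$. By \eqref{skew} their difference is $\sum_sc(s)(d(1)-d(s))\chi_E(s)=c_E\dim E$. Now use \eqref{aminusa}.
\end{proof}

\section{Restriction to parabolic subgroups}

In this section we prove Theorem \ref{thm2}. Fix $E\in\Irr W$, and let $W'$ be the stabiliser of $b\in\h$. Write $\bc'=\sum_{H\ni b}\bc_H$. The operations $\gr^\pm$ now refer to the $c$-function of $W'$.

\subsection{Multiplicity lattices}\label{mult}
Decompose $M_E=\bigoplus_{E'}M_{E'}\otimes U_{E'}$ as a module for the Hecke algebra of $W'$ over $\C(q)$. Thus $\dim U_{E'}=[E:E']$.

\begin{lem}
For each $q_0$ there are lattices $U^\pm_{E'}$ in $KU_{E'}$ such that
$$\gr^+\Lambda_E^+=\bigoplus_{E'}\Lambda^+_{E'}\otimes U^+_{E'},\qquad\gr^-\Lambda_E^-=\bigoplus_{E'}\Lambda^-_{E'}\otimes U^-_{E'}.$$
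They satisfy
\begin{equation}\label{defect}
\Res\sJ_W\chi_E-\sJ_{W'}\Res\chi_E=\sum_{E'}\Big(\sum_{q_0}[U^-_{E'}:U^+_{E'}]\Big)\chi_{E'} .
\end{equation}
\end{lem}

\begin{proof}
Take $z_0$ over $q_0$ with $0<\re z_0\leq1$. The objects $\Res\Delta(E)\subseteq\Res\nabla(E)$ are lattices in one object of $\cO_K(W')$. The functor $\KZ$ identifies its multiplicity spaces with the $KU_{E'}$. By \ref{facts}(b) there are lattices $U^\pm_{E'}$ with
$$\gr^+\Res\Delta(E)=\bigoplus\Delta(E')\otimes U^+_{E'},\qquad\gr^-\Res\nabla(E)=\bigoplus\nabla(E')\otimes U^-_{E'}.$$
Applying $\KZ$ and Lemma \ref{twolattices} gives the first claim. Passing to $\gr^\pm$ does not change an index, so
$$\Res\Jan_{z_0}(E)=\sum_{E'}\Big([E:E']\Jan_{z_0}(E')+[U^-_{E'}:U^+_{E'}]\,\chi_{E'}\Big).$$
Sum over $z_0$ and use \eqref{period}.
\end{proof}

\subsection{The connection near $b$}\label{gauge}
Choose a $W'$-stable ball about $b$ which meets only the reflecting hyperplanes through $b$. On it the connection \eqref{KZconn} is $\mathrm{d}-z(\omega'+\eta)$, where $\mathrm{d}-z\omega'$ is the connection for $W'$ and $\eta$ is holomorphic. As base point we take a regular point $b+x$, with $x$ so small that $b+tx$ lies in the ball for $|t|\leq3$. Write $E=\bigoplus E'\otimes N_{E'}$ as a $W'$-module. The monodromy of $\mathrm{d}-z\omega'$ on $E$ is then $\bigoplus\rho_{E'}\otimes1$.

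\begin{lem}
There is an element $\Phi\in GL(\cN\otimes E)$ with the following properties.
\begin{enumerate}
\item[(i)] It intertwines $\bigoplus\rho_{E'}\otimes1$ with the restriction of $\rho_E$ to the braid group of $W'$.
\item[(ii)] Grade $K\otimes E$ by the eigenvalues of $\bc'$. Then $\gr^\pm\Phi^{-1}(R\otimes E)=R\otimes E$, with the sign $+$ if $\re z_0\geq0$ and the sign $-$ if $\re z_0<0$.
\end{enumerate}
\end{lem}

\begin{proof}
Along the line $b+tx$ flat sections satisfy $tY'=z(\bc'+\sum_{i\geq1}\eta_it^i)Y$. We use the Hilbert--Schmidt norm attached to a $W$-invariant inner product on $E$. Then $\|\eta_i\|\leq C2^{-i}$, and $\ad\bc'$ is Hermitian. Its eigenvalues form a finite set $\Sigma\subset\Z$, stable under change of sign. Define $\Phi_0=1$ and
\begin{equation}\label{frob}
(j-z\ad\bc')\Phi_j=z\sum_{i=1}^j\eta_i\Phi_{j-i}\quad(j\geq1),\qquad\Phi=\sum_{j\geq0}\Phi_j .
\end{equation}

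For non-real $z$ this is the usual non-resonant Frobenius series. As $x$ varies, $\Phi_j$ is a $W'$-equivariant homogeneous polynomial of degree $j$, and the sum is holomorphic on the ball. The form $\Theta=\mathrm{d}\Phi-z(\omega'+\eta)\Phi+z\Phi\omega'$ vanishes on the radial vector field and has no homogeneous term of degree zero. Since both connections are flat, its lowest homogeneous term would satisfy $j\Theta_j=z[\bc',\Theta_j]$ with $j\geq1$. So $\Theta=0$, which gives (i).

Next we show that the entries of $\Phi$ lie in $\cN$. Put $g(z)=\prod_{0<\delta\in\Sigma}\sin(\pi\delta z)$. By \eqref{frob} each $g\Phi_j$ is entire. Let $D$ be a positive common multiple of the non-zero elements of $\Sigma$. We estimate on the circles $|z|=m+1/(2D)$, for $m\in\Z_{>0}$. There the numbers $\epsilon_j=\min_{\delta\in\Sigma}|j-z\delta|$ are at least $1/(2D)$. For any $r$, at most $|\Sigma|(2r+1)$ of them are at most $r$. So the $i$-th smallest is at least $\epsilon i$, where $\epsilon>0$ does not depend on $z$.

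Put $S_j=\sum_{i\leq j}2^i\|\Phi_i\|$. Then \eqref{frob} gives $S_j\leq(1+C|z|/\epsilon_j)S_{j-1}$. With $\kappa=C|z|/\epsilon$ we obtain
$$\sum_j\|\Phi_j\|\leq S_0\sum_j2^{-j}\prod_{i=1}^j\Big(1+\frac\kappa i\Big)=S_0\,2^{\kappa+1}.$$
By the maximum principle $g\Phi$ is entire of exponential type.

For (ii) we use the Poincar\'e--Dulac normal form, with $z$ as a parameter near $z_0$. Set $G_0=1$ and solve
$$(j-z\ad\bc')G_j+\nu_j=z\sum_{i=1}^j\eta_iG_{j-i}-\sum_{i=1}^{j-1}G_{j-i}\nu_i ,$$
taking $\nu_j$ in the kernel of $j-z_0\ad\bc'$ and $G_j$ in its image. These matrices are holomorphic near $z_0$, and only finitely many $\nu_j$ are non-zero. The series $G(t)=\sum G_jt^j$ is a formal gauge transformation from the Fuchsian system
$$tY'=\Big(z\bc'+\sum_j\nu_jt^j\Big)Y$$
to the original one. It therefore converges for $|t|<3$, holomorphically in $z$ near $z_0$, and is invertible there.

By uniqueness of the Frobenius series, $\Phi=G(1)\Phi^\nu$, where $\Phi^\nu$ is the Frobenius series of the new system at $t=1$. A non-zero $\nu_j$ shifts the eigenvalues of $\bc'$ by the real number $j/z_0$. So $\Phi^\nu-1$ strictly raises them if $z_0>0$, strictly lowers them if $z_0<0$, and is zero otherwise. In particular $\Phi$ is invertible. Since $G(1)\in GL(R\otimes E)$, we have $\Phi^{-1}(R\otimes E)=(\Phi^\nu)^{-1}(R\otimes E)$, and (ii) follows.
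\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
By Schur's lemma and Lemma \ref{gauge}(i),
$$\Phi^{-1}X_E=\bigoplus_{E'}X_{E'}\otimes u_{E'}$$
for isomorphisms $u_{E'}:\cN\otimes_{\C(q)}U_{E'}\to\cN\otimes N_{E'}$. Fix bases of $M_E$, $M_{E'}$, $U_{E'}$ over $\C(q)$ and of $E$, $E'$, $N_{E'}$ over $\C$. For a lattice $L$ in one of these spaces, extended to $K$, let $v(L)$ be the valuation of the determinant of a basis of $L$. Thus $[L':L]=v(L)-v(L')$.

Fix $E'$ with $m=[E:E']>0$, and consider the function on $\C$
$$\varphi(z_0)=\frac{\ord_{z_0}\det X_E}{\dim E}-\frac{\ord_{z_0}\det X_{E'}}{\dim E'}-\frac{\ord_{z_0}\det u_{E'}}{m}.$$
Choose the sign as in Lemma \ref{gauge}(ii) and put $\varpi=z-z_0$. By \ref{facts}(a) and Lemma \ref{twolattices} there are integers $\sigma,\sigma'$ with
$$X_E^{-1}(R\otimes E)=\varpi^\sigma\Lambda_E^\pm,\qquad X_{E'}^{-1}(R\otimes E')=\varpi^{\sigma'}\Lambda_{E'}^\pm .$$
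Apply $\gr^\pm$ to the first equality. Lemmas \ref{mult} and \ref{gauge}(ii) then give
$$u_{E'}^{-1}(R\otimes N_{E'})=\varpi^{\sigma-\sigma'}U_{E'}^\pm .$$
When we take determinants, $\sigma$ and $\sigma'$ cancel from $\varphi$, leaving
$$\varphi(z_0)=\varphi^\pm(q_0),\qquad\text{where}\quad\varphi^\pm(q_0)=\frac{v(U^\pm_{E'})}m+\frac{v(\Lambda^\pm_{E'})}{\dim E'}-\frac{v(\Lambda_E^\pm)}{\dim E}.$$

The functions $\varphi^\pm$ have finite support. Indeed, by Proposition \ref{aformula} we have $\Lambda_E^+=\Lambda_E^-$ for all but finitely many $q_0$. At such a point $\cH_R$ maps onto $\End_R(\Lambda_E^+)$, by Lemma \ref{twolattices}, so all $\cH_R$-lattices in $KM_E$ are proportional. The same holds for $W'$. Discard the finitely many further points at which the matrices of the generators have a pole, or at which the decomposition of $M_E$ in \ref{mult} is not invertible over $R$. At the remaining points we may take all the lattices to be spanned by the fixed bases, so that $\varphi^\pm(q_0)=0$.

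The points over a given $q_0$ form a coset of $\Z$. Therefore
$$\sum_{0<|z_0|\leq r}\frac{\varphi(z_0)}{z_0}=\Big(\sum_{q_0}\big(\varphi^+(q_0)-\varphi^-(q_0)\big)\Big)\log r+O(1).$$
The left-hand side is bounded by \eqref{lind}, so the coefficient of $\log r$ vanishes. By Proposition \ref{aformula}, applied to $W$ and to $W'$, this says that
$$\sum_{q_0}[U^-_{E'}:U^+_{E'}]=[E:E']\,(a_E-a_{E'}).$$
Substituting in \eqref{defect} gives $\Res\sA_W\chi_E=\sA_{W'}\Res\chi_E$. \qed

\section{Jack functions}

\subsection{Grading by codimension}\label{tridiag}
Let $\cC_i$ be the space of class functions supported on the elements whose fixed space has codimension $i$. These spaces are orthogonal for every $\langle\,,\rangle_\alpha$. Multiplying by a reflection changes the codimension by at most one. So $\sC=\sC_++\sC_0+\sC_-$, with terms of degree $1$, $0$ and $-1$. Since $\sC$ is self-adjoint, $\sC_+^*=\sC_-$ and $\sC_0^*=\sC_0$.

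\begin{prop}
There is a self-adjoint operator $\sB$ of degree zero such that
$$\sA=\sC_++\sB,\qquad\sD_\alpha=\alpha\,\sC_++\sC_-+\sC_0+(\alpha-1)\sB .$$
\end{prop}

\begin{proof}
Every $w$ lies in a parabolic subgroup with fixed space $\h^w$. So $\cC_{\geq i}$ is the common kernel of the restrictions to the parabolic subgroups of rank less than $i$. By Theorem \ref{thm2} it is stable under $\sA$, so $\sA$ has no component of negative degree.

Let $\bar\sA$ be the operator $\sA$ for the parameter $-k$. By the same argument, its adjoint has no component of positive degree. Proposition \ref{aformula} gives $\bar\sA^*\chi_E=\bar a_E\chi_E-\sJ\chi_E$. Hence, using \eqref{aminusa},
$$\sA-\bar\sA^*=\sC,\qquad\sD_\alpha=\alpha\sA-\bar\sA^*=(\alpha-1)\sA+\sC .$$
The first equality forces $\sA=\sC_++\sB$ with $\sB$ of degree zero, and the second gives the formula for $\sD_\alpha$. Finally \eqref{skew} gives
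$$\sA-\sA^*=\sC\,d-d\,\sC=\sC_+-\sC_- ,$$
so $\sB=\sB^*$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
On $\cC_i$ the form $\langle\,,\rangle_\alpha$ is $\alpha^{\dim\h-i}\langle\,,\rangle$. So for this form $\sB$ and $\sC_0$ are self-adjoint, and $\alpha\sC_+$ is adjoint to $\sC_-$. Proposition \ref{tridiag} now proves (i).

Put $e_E(\alpha)=\alpha a_E-\bar a_E$. We claim that
\begin{equation}\label{gap}
F\prec E\quad\Longrightarrow\quad e_F(\alpha)<e_E(\alpha)\ \text{ for all }\alpha>0 .
\end{equation}
We may assume that $E$ covers $F$, so that the coefficient $\mu$ of $\chi_F$ in $\sJ\chi_E$ is non-zero. The set $\{X:X\preceq E\}$ is closed downwards, and remains so when $E$ and $F$ are removed. So $\sD_\alpha$ acts on a two-dimensional subquotient of $\cC(W)$ by
$$\begin{pmatrix}e_E(\alpha)&0\\(1-\alpha)\mu&e_F(\alpha)\end{pmatrix}.$$
By (i) this matrix is diagonalisable for $\alpha>0$. Hence $e_E(\alpha)\neq e_F(\alpha)$ for positive $\alpha\neq1$. At $\alpha=1$ the difference is $c_E-c_F>0$. This proves \eqref{gap}, and (ii) follows by letting $\alpha$ tend to $\infty$ and to $0$.

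By \eqref{gap} there is a unique eigenvector $Q_E(\alpha)$ of $\sD_\alpha$ in $\chi_E+\spn\{\chi_F:F\prec E\}$. It has eigenvalue $e_E(\alpha)$ and is continuous in $\alpha>0$. If $c_F\neq c_E$ then $e_F(\alpha)=e_E(\alpha)$ for at most one $\alpha$. By (i) and continuity, $Q_F(\alpha)$ is then orthogonal to $Q_E(\alpha)$ for all $\alpha>0$. The $Q_F(\alpha)$ with $c_F<c_E$ have the same span as the corresponding $\chi_F$. So $Q_E(\alpha)=P_E(\alpha)$, proving (iii). \qed

\subsection{Factorisation}\label{minors}
Let $\Omega(\alpha)$ be the symmetric matrix of polynomials $\langle\chi_E,\chi_F\rangle_\alpha$.

\begin{cor}
For each $\gamma$, all roots of the principal minor of $\Omega(\alpha)$ indexed by $\{E:c_E\leq\gamma\}$ are non-positive rational numbers.
\end{cor}

\begin{proof}
The matrix identity $\Omega\,\sD_\alpha=\sD_\alpha^{\,t}\,\Omega$ holds for $\alpha>0$, and hence for all $\alpha\in\C$. For $\alpha\neq0$ the bilinear form $\Omega(\alpha)$ is non-degenerate. Let $V$ be the span of the $\chi_E$ with $c_E\leq\gamma$. Then $V$ and its orthogonal $V^\perp\cong(\cC(W)/V)^*$ are stable under $\sD_\alpha$. At a non-zero root of the minor they intersect non-trivially, so $e_F(\alpha)=e_E(\alpha)$ for some $E,F$ with $c_F\leq\gamma<c_E$. This is a non-trivial linear equation over $\Q$. Finally, positive $\alpha$ are not roots because the form is then definite.
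\end{proof}

When the trivial character is the only one with $c_E\leq\gamma$, the minor is $|W|^{-1}\sum_w\alpha^{d(w)}$. By the Shephard--Todd formula its roots are the negatives of the exponents of $W$.

\section{Truncated induction}

\subsection{Proof of Theorem \ref{thm3}}\label{proof3}
By Theorem \ref{thm1}(ii), the span of the $\chi_E$ with $a_E\leq n$ is stable under $\sA$. The eigenvalues of $\sA$ are at most $n$ on this span and greater than $n$ on the quotient. So the span is the sum of the generalised eigenspaces with eigenvalue at most $n$. By Theorem \ref{thm2} restriction respects generalised eigenspaces. This proves (i).

Let $\pi_W\chi_E$ be the component of $\chi_E$ in the generalised $a_E$-eigenspace, and extend $\pi_W$ linearly. Then
$$\pi_W\chi_E\in\chi_E+\spn\{\chi_F:a_F<a_E\},$$
so $\pi_W$ is invertible. Let $\tRes$ be the adjoint of $\tInd$. Project the equality $\Res\chi_E=\sum[E:E']\chi_{E'}$ to the generalised $a_E$-eigenspace. The terms with $a_{E'}<a_E$ disappear, and we obtain
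\begin{equation}\label{intertw}
\Res^W_{W'}\circ\,\pi_W=\pi_{W'}\circ\tRes^W_{W'} .
\end{equation}
Taking adjoints proves (ii), with $h_W=(\pi_W^*)^{-1}$. In particular truncated induction is transitive.

An element is elliptic precisely when it lies in no proper parabolic subgroup. So by \eqref{intertw}, $\pi_{W'}$ maps $\Dist(W')$ isomorphically onto the class functions supported on the elliptic elements of $W'$. For $W'=W$ this gives the first claim of (iii). The normaliser $N_W(W')$ preserves $d$ and the parameter of $W'$. By Proposition \ref{aformula} it therefore preserves the $a$-function, and commutes with $\sA_{W'}$ and $\pi_{W'}$. Thus the dimension of $\Dist(W')^{N_W(W')}$ is the number of $N_W(W')$-orbits on the elliptic elements of $W'$.

Each $w\in W$ is elliptic in exactly one parabolic subgroup, namely the pointwise stabiliser of $\h^w$. So the two sides of the map in (iii) have the same dimension. By induction on the rank and transitivity, $\cC(W)$ is spanned by the spaces $\tInd_{W'}^W\Dist(W')$. Truncated induction is invariant under conjugation. So it is enough to use one $W'$ from each conjugacy class, and to average over its normaliser. The map is therefore surjective, and hence bijective. \qed

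\subsection{Example}
Let $W$ have type $B_2$, with weights $L_2>L_1>0$. The values $0$, $L_1$, $L_2$ of the $a$-function come from the three classes of proper parabolic subgroups. The two elliptic classes account for the remaining values $2L_2-L_1$ and $2L_1+2L_2$. When $L_1=L_2$ there are three characters of degree $L_1$ in our grading, namely the reflection character $\chi$ and two linear characters $\chi'$, $\chi''$. Then $\Dist(W)$ is spanned by $\chi-\chi'-\chi''$ and the sign character. So $\Dist(W)$ need not be spanned by irreducible characters.

\subsection{Coxeter groups}\label{coxeter}
Suppose that $W\neq1$ is real. Let $\tilde a_E$ be the largest value of $a_{E'}$, where $E'$ runs over the constituents of the restrictions of $E$ to proper parabolic subgroups. The following recursion is known from Lusztig's calculations in each type, see \cite{L84,L03,Gec}. It is the counterpart of the theorem that distinguished nilpotent orbits are induced.

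\begin{cor}
If $c_E\leq0$ then $a_E=\tilde a_E$. If $c_E\geq0$ then $a_E=c_E+\tilde a_{E\otimes{\rm sgn}}$.
\end{cor}

\begin{proof}
We have $a_E\geq\tilde a_E$ by Theorem \ref{thm3}(i). Suppose that the inequality is strict. By \eqref{intertw}, $f=\pi_W\chi_E$ is supported on elliptic elements. In a real group the determinant of $w$ gives the parity of the codimension of $\h^w$, so $\sC_0=0$. Hence $\langle\sC f,f\rangle=0$.

The function $f$ is obtained by applying a real polynomial in $\sA$ to $\chi_E$. So $f=\chi_E+\sum_{F\prec E}x_F\chi_F$ with real $x_F$. Some $x_F$ is non-zero, because $f(1)=0$. Thus
$$0=c_E+\sum_Fx_F^2c_F<c_E\Big(1+\sum_Fx_F^2\Big),$$
and $c_E>0$. This proves the first claim. For the second, note that $c_{E\otimes{\rm sgn}}=-c_E$, and that $\bar a_E=a_{E\otimes{\rm sgn}}$ by Proposition \ref{aformula}. Apply the first claim to $E\otimes{\rm sgn}$ and use \eqref{aminusa}.
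\end{proof}

\section{Further questions}

\subsection{Partial resolutions}
Although $(\h\oplus\h^*)/W$ rarely has a symplectic resolution, it always has $\Q$-factorial terminalisations. The two-dimensional torus of \ref{motivation} acts on them.

\begin{question}
Is $\sD_\alpha$ multiplication by a divisor on an equivariant stringy cohomology of a terminalisation? Is $\sA$ always diagonalisable?
\end{question}

\subsection{Infinite Coxeter groups}
Let $W$ be a Coxeter group of finite rank with a positive integral weight function. By Theorem \ref{thm2} the operators $\sA$ act on the space of compatible families of class functions on the finite parabolic subgroups of $W$. The largest eigenvalue is the largest weight of an element of a finite standard parabolic subgroup. By \cite{HX} this is also the maximum of Lusztig's $a$-function on $W$.

\begin{question}
For arbitrary positive weights, is every value of Lusztig's $a$-function on $W$ an eigenvalue of this operator?
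\end{question}

A positive answer would follow from Lusztig's conjectures \cite[13.12 and 14.2]{L03}. Our method does not reach it, because the connection \eqref{KZconn} is not available when there are infinitely many reflections.

\end{document}
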